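\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

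\begin{document}

\title{Phase transition and layering of hard spheres in hyperbolic and symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 82B26, 60G55. Secondary: 43A90, 52C17}
\keywords{Hard sphere model, Gibbs measure, symmetric space, spherical functions}

\begin{abstract}
We prove that the hard sphere model has a phase transition in hyperbolic space of every dimension $d\geq 2$, and in every Riemannian symmetric space of non-compact type, for all sufficiently large radii $r$. We also locate the transition: uniqueness of the Gibbs measure first fails at fugacity $(\e+o(1))/\Vol(B_{2r})$ as $r\to+\infty$. Beyond this value we construct Gibbs measures in which dense and dilute horospherical layers alternate. The proof turns the $L^q$-integrability of tempered spherical functions into variance bounds that hold for all boundary conditions. These reduce the model to a delay equation, whose oscillations we show to persist.
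\end{abstract}

\maketitle

\section{Introduction}

The hard sphere model is the simplest continuum model of matter. Its particles are balls of a fixed radius, which interact only by being forbidden to overlap. Simulations going back to Alder and Wainwright \cite{AW} indicate that this constraint alone produces a \emph{phase transition}, and proving so is a classical problem in statistical mechanics. Transitions have been established for continuum systems with two species or with attractive long range forces, see \cite{Ruelle,LMP}, but we know of no proof for hard spheres in Euclidean space.

Random sphere packings in hyperbolic space were studied by Bowen and Radin in \cite{BR}, and Bowen, Michelen and Perkins recently proved in \cite{BMP} that the hard sphere model has a phase transition in the hyperbolic plane. In a different direction, Bj\"orklund and Byl\'ehn developed in \cite{BB} a spectral theory for the fluctuations of random measures on commutative spaces. One of their main ideas is that $L^q$-integrability of spherical functions saves a power of the volume in the variance of statistics over large balls.

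We apply this idea to the hard sphere model. The outcome is a phase transition in hyperbolic spaces of all dimensions and in symmetric spaces of all ranks, for every large radius, together with the asymptotic value of the critical fugacity and a description of an ordered phase.

\subsection{Gibbs measures for hard spheres}

Let $X=G/K$ be a Riemannian symmetric space of non-compact type with distance $d$, volume measure $m$ and basepoint $x_o$. Given a radius $r>0$ we write
\[
R=2r,\qquad B(x)=\{y\in X: d(x,y)<R\},\qquad V=V_R=m(B(x)).
\]
A \emph{packing} is a set $\eta\subset X$ whose points are at mutual distance at least $R$. Fix a \emph{fugacity} $\lambda>0$. By an \emph{activity} we mean a Borel function $a:X\to[0,\lambda]$ with bounded support, and we let $\mu_a$ be the law of the Poisson process with intensity $a\,dm$ conditioned on being a packing. A probability measure on packings is a \emph{Gibbs measure} if, for every bounded Borel set $\Lambda$, the conditional law of $\eta\cap\Lambda$ given $\eta\setminus\Lambda$ is $\mu_a$, where $a$ equals $\lambda$ on $\Lambda\setminus\bigcup_{y\in\eta\setminus\Lambda}B(y)$ and vanishes elsewhere. Gibbs measures always exist, and the \emph{critical fugacity} is
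\[
\lambda_c(r)=\inf\{\lambda>0:\text{there is more than one Gibbs measure}\}\in(0,+\infty].
\]

\noindent\textbf{Question}: \textit{Does the hard sphere model on $X$ have a phase transition, in the sense that $\lambda_c(r)<+\infty$? If so, how large is $\lambda_c(r)$?}

\medskip

We recall the closest earlier results. Michelen and Perkins proved in \cite{MP1,MP2} a uniqueness theorem for repulsive gases which in our setting gives
\begin{equation}\label{EqMP}
\lambda_c(r)\geq \e/V .
\end{equation}
This is the continuum counterpart of the threshold for the hard-core model on the $\Delta$-regular tree, which is asymptotic to $\e/\Delta$, see Kelly \cite{Kelly}. On the tree, the transition comes from the bipartite structure, which $X$ does not have.

The positive answer in \cite{BMP} concerns $X=\bH^2$. It starts from the optimally dense periodic packings attached to regular triangulations of $\bH^2$, which exist for a sequence of radii tending to infinity. No such sequence of optimal packings is known in higher dimensions, and to our knowledge the Question has been open for every $X$ of dimension at least three. We answer both parts of it for all $X$ and all large $r$.

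\begin{theorem}\label{Theorem1}
Let $X$ be a Riemannian symmetric space of non-compact type and let $\e<c_1<c_2<+\infty$. There is an $r_o$ such that, whenever $r\geq r_o$ and $c_1\leq\lambda V\leq c_2$, the hard sphere model has a Gibbs measure that is not $G$-invariant, and hence more than one Gibbs measure. In particular,
\[
\lim_{r\to+\infty}\lambda_c(r)\,\Vol_X(B_{2r}(x_o))=\e .
\]
\end{theorem}

Thus the constant in Equation \eqref{EqMP} is optimal in each of these spaces. They include real and complex hyperbolic spaces as well as the Siegel upper half spaces. Inserting the volume of a real hyperbolic ball gives the following.

\begin{corollary}
For every $d\geq2$ and all sufficiently large $r$, the hard sphere model on $\bH^d$ has a phase transition, and in curvature $-1$,
\[
\lambda_c(r)\sim\frac{2^{d-1}(d-1)\,\e}{\Vol(S^{d-1})}\,\e^{-2(d-1)r},\qquad r\to+\infty .
\]
\end{corollary}

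\begin{remark}
The radius has to be large compared to the curvature scale, so nothing follows for Euclidean space. We also make no claim about the limit $\lambda\to+\infty$ with $r$ fixed, which is the regime related to optimal packings.
\end{remark}

\subsection{Layered Gibbs measures}

For $c>\e$, the map $F(u)=c\,\e^{-u}$ has a unique orbit $u_-<u_+$ of period two, see Lemma \ref{LemmaCycle}. The density of our Gibbs measures alternates between approximately $u_+/V$ and $u_-/V$ along a Busemann function $b:X\to\R$, defined in Subsection \ref{SubsecPrelim}. In the upper half space model of $\bH^d$, $b$ is the logarithm of the last coordinate.

\begin{theorem}\label{Theorem2}
Let $c>\e$ and let $\lambda=\lambda(r)$ satisfy $\lambda V\to c$ as $r\to+\infty$. For all large $r$ there are a Gibbs measure with intensity measure $V^{-1}u_r(b(x))\,dm(x)$, where $u_r$ is continuous, and real numbers $(p_n)_{n\in\Z}$ depending on $r$, such that the following hold.
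\begin{enumerate}
\item $|p_{n+1}-p_n-2r|$ is bounded by a constant depending only on $X$ and $c$.
\item For every $\varepsilon>0$ there is an $L$ such that, for all large $r$ and all $s\in[p_n+L,p_{n+1}-L]$,
\[
|u_r(s)-u_+|\leq\varepsilon\ \text{ if $n$ is even},\qquad |u_r(s)-u_-|\leq\varepsilon\ \text{ if $n$ is odd}.
\]
\end{enumerate}
\end{theorem}

\subsection{Variance bounds from spherical functions}

Following techniques of Gorodnik and Nevo \cite{GN}, it is shown in \cite[Section 5]{BB} that if the spherical functions carrying the spectral measure of a random measure are bounded in $L^q$, then the spherical transform of a ball of volume $V$ is $O(V^{1-1/q})$ on that spectrum, and that this controls the number variance. Our measures are not invariant, so we use the same estimate on the Plancherel spectrum and transfer it to $\mu_a$ through a Poincar\'e inequality.

To state the result, let $\Xi$ be the Harish-Chandra spherical function, which belongs to $L^q(X)$ for all $q>2$. Write $\bS f(\eta)=\sum_{x\in\eta}f(x)$ for the linear statistic of a bounded Borel function $f$, and define the \emph{vacancy function} of an activity $a$ by
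\[
v_a(x)=\mu_a(\{\eta:\eta\cap B(x)=\varnothing\}).
\]
The intensity measure of $\mu_a$ is $a\,v_a\,dm$.

\begin{theorem}\label{Theorem3}
Let $q>2$ and suppose that $\theta:=\lambda\norm{\Xi}_{L^q(X)}V^{1-1/q}\leq\frac12$. Then every activity $a$ satisfies
\[
\Var_{\mu_a}(\bS f)\leq 2\int_X|f|^2a\,dm
\]
for all bounded Borel functions $f$, and
\begin{equation}\label{EqMeanField}
\Big|\log v_a(x)+\int_{B(x)}a\,v_a\,dm\Big|\leq 4\theta\lambda V,\qquad x\in X .
\end{equation}
\end{theorem}

When $\lambda V$ is bounded, the error in the \emph{mean field equation} \eqref{EqMeanField} is exponentially small in $r$ on both sides of the transition. This explains the layers. Most of the ball $B(x)$ lies near the height $b(x)-R$, so a density $u(b(x))/V$ should roughly satisfy $u(s)=F(u(s-R))$, and the fixed point of $F$ is unstable exactly when $c>\e$. Two things have to be proved to make this rigorous: that there are states whose density depends on the height alone, and that the errors do not wash out the oscillation over infinitely many layers.

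\subsection{Structure of the paper}

Section \ref{SecBalls} contains the facts about large balls that we need, and Theorem \ref{Theorem3} is proved in Section \ref{SecVariance}. In Section \ref{SecHoroball} we construct a state in a horoball whose density is a function of the height. The resulting one-dimensional equation is analyzed in Section \ref{SecFronts}, and Theorems \ref{Theorem1} and \ref{Theorem2} are deduced in Section \ref{SecProofs}. The Appendix recalls the proof of Equation \eqref{EqMP}.

\section{Large balls in symmetric spaces}\label{SecBalls}

After fixing notation, we bound the operator of integration over balls in Subsection \ref{SubsecTransform} and find the limiting distribution of the height in a ball in Subsection \ref{SubsecHeights}. The structure theory used here can be found in \cite{Helgason,Knapp}.

\subsection{Preliminaries}\label{SubsecPrelim}

The group $G$ is connected and semisimple with finite center. Let $G=NAK$ be an Iwasawa decomposition, $\fa$ the Lie algebra of $A$, $\fa^+$ the open positive chamber and $\varrho$ the half sum of the positive roots $\alpha$, counted with multiplicities $m_\alpha$. The unit vector $H_o\in\fa$ with $\varrho=|\varrho|\langle H_o,\cdot\rangle$ lies in $\fa^+$. We define the \emph{height} and the vertical geodesic by
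\[
b(n\exp(H).x_o)=\langle H_o,H\rangle,\qquad \gamma(s)=\exp(sH_o).x_o .
\]
The function $b$ is $1$-Lipschitz, and $b(g.x)=b(g.x_o)+b(x)$ for $g\in NA$. The group $U=N\exp(H_o^\perp)$ is solvable and unimodular, and acts simply transitively on each level set of $b$. In the coordinates $x=g.\gamma(s)$ with $g\in U$,
\begin{equation}\label{EqHoroCoordinates}
dm(x)=\e^{-2|\varrho|s}\,dg\,ds
\end{equation}
for a Haar measure $dg$ on $U$. In polar coordinates $x=k\exp(H).x_o$ with $k\in K$ and $H\in\fa^+$, we have $d(x,x_o)=|H|$, and $dm$ is a constant multiple of $J(H)\,dk\,dH$, where
\[
J(H)=\e^{2\varrho(H)}\prod_{\alpha>0}(1-\e^{-2\alpha(H)})^{m_\alpha}.
\]
For $s\geq1$ we have $J(sH)\leq s^{\dim N}\e^{2(s-1)\varrho(H)}J(H)$, so that $V_{sR}\leq s^{\dim X}\e^{2|\varrho|(s-1)R}V_R$. Hence there is a constant $C=C(X)$ such that
\begin{equation}\label{EqAdmissible}
m(B(x)\triangle B(y))\leq CV d(x,y),\qquad x,y\in X,\ R\geq1 .
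\end{equation}

\subsection{The spherical transform of a ball}\label{SubsecTransform}

Let $T$ be the self-adjoint operator on $L^2(X)$ given by $Tf(x)=\int_{B(x)}f\,dm$. The next Lemma is the estimate of \cite[Subsection 5.2]{BB} for the Plancherel spectrum.

\begin{lemma}\label{LemmaNorm}
For every $q>2$ we have $\norm{T}\leq\norm{\Xi}_{L^q(X)}V^{1-1/q}$.
\end{lemma}

\begin{proof}
The operator $T$ is convolution with a radial function. By the Plancherel Theorem for $X$, its norm is the supremum of $|\int_{B(x_o)}\omega\,dm|$ over the spherical functions $\omega$ in the support of the Plancherel measure. These satisfy $|\omega|\leq\Xi$, and H\"older's inequality finishes the proof.
\end{proof}

\subsection{The distribution of heights in a ball}\label{SubsecHeights}

Let $\nu_R$ be the law of $R+b(y)-b(x)$ when $y$ is uniformly distributed in $B(x)$. It is supported in $[0,2R]$, and it does not depend on $x$ because $NA$ acts transitively.

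\begin{lemma}\label{LemmaHeights}
As $R\to+\infty$, the measures $\nu_R$ converge weakly to an absolutely continuous probability measure $\nu$ with support $[0,+\infty)$.
\end{lemma}

\begin{proof}
Take $x=x_o$ and $y=k\exp(H).x_o$, where $k$ is Haar distributed and independent of $H$. Write $H=(R-t)H_o+\sqrt R\,Y$ with $Y\perp H_o$. The condition $|H|<R$ becomes $|Y|^2<2t-t^2/R$, and $2\varrho(H)=2|\varrho|(R-t)$. For fixed $(t,Y)$ we have $\alpha(H)\to+\infty$ for every positive root. By dominated convergence, the law of $(t,Y)$ therefore converges to the one with density proportional to $\e^{-2|\varrho|t}$ on $\{|Y|^2<2t\}$. In particular, the limit law of $t$ has a positive density on $(0,+\infty)$, and $\alpha(H)\to+\infty$ in probability.

Let $M$ be the centralizer of $A$ in $K$ and let $w\in K$ represent the longest element of the Weyl group, so that $wH_o=-H_o$. Almost every $k$ lies in the open Bruhat cell, where $k=nwm_k\exp(H_k)n'$ with $n,n'\in N$, $m_k\in M$ and $H_k\in\fa$ depending continuously on $k$. Since $\exp(-H)n'\exp(H)$ tends to the identity, the distance from $y$ to $n\exp(w(H+H_k)).x_o$ tends to zero in probability. Consequently
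\[
R+b(y)=t+\zeta(k)+o(1),\qquad \zeta(k)=-\langle H_o,H_k\rangle .
\]
So $\nu_R$ converges to the convolution $\nu$ of the limit law of $t$ with the law of $\zeta$, and $\nu$ is absolutely continuous. Its support lies in $[0,+\infty)$ since that of $\nu_R$ does. It is all of $[0,+\infty)$ because $\zeta$ is continuous at $w$ and $\zeta(w)=0$.
\end{proof}

\section{Variance bounds and the mean field equation}\label{SecVariance}

In this Section we prove Theorem \ref{Theorem3}. We assume throughout that $\theta\leq\frac12$, so that $\lambda\norm{T}\leq\theta\leq\frac12$ by Lemma \ref{LemmaNorm}.

\subsection{A Poincar\'e inequality}

The partition function of an activity $a$ is
\[
Z(a)=\sum_{n\geq0}\frac1{n!}\int_{X^n}\prod_{i}a(x_i)\prod_{i<j}\chi_{\{d(x_i,x_j)\geq R\}}\,dm^{\otimes n}(x_1,\dots,x_n).
\]
The sum is finite, and $v_a(x)=Z(a\chi_{X\setminus B(x)})/Z(a)$. Let $I_x(\eta)$ be the indicator of the event $\eta\cap B(x)=\varnothing$. Expanding both sides as series gives the Georgii--Nguyen--Zessin identity
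\begin{equation}\label{EqGNZ}
\bE_{\mu_a}\sum_{x\in\eta}\Psi(x,\eta\setminus x)=\bE_{\mu_a}\int_X a(x)I_x(\eta)\Psi(x,\eta)\,dm(x).
\end{equation}
For a real function $\Phi$ of the packing we put $D_x\Phi(\eta)=\Phi(\eta\cup x)-\Phi(\eta)$ and
\[
\cE(\Phi)=\bE_{\mu_a}\int_Xa(x)I_x\,(D_x\Phi)^2\,dm(x).
\]
The following Lemma is an instance of the Bochner method of Boudou, Caputo, Dai Pra and Posta \cite{BCDP} and of Kondratiev, Kuna and Ohlerich \cite{KKO}. For the hard-core model on graphs, a bound of this kind beyond the uniqueness threshold appears in \cite{CCCYZ}. We include the proof.

\begin{lemma}\label{LemmaPoincare}
For every activity $a$ and every real $\Phi\in L^2(\mu_a)$ we have $\Var_{\mu_a}(\Phi)\leq2\,\cE(\Phi)$.
\end{lemma}

\begin{proof}
Consider the operator
\[
\cL\Phi(\eta)=\sum_{y\in\eta}D_y\Phi(\eta\setminus y)-\int_Xa(y)I_y(\eta)D_y\Phi(\eta)\,dm(y).
\]
The number of points is bounded, so Equation \eqref{EqGNZ} shows that $\cL$ is the bounded self-adjoint operator on $L^2(\mu_a)$ with quadratic form $\cE$. If $\cE(\Phi)=0$, then removing points one at a time gives $\Phi=\Phi(\varnothing)$ almost surely. Thus the kernel of $\cL$ consists of the constants.

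When $I_x(\eta)=1$, subtracting $\cL\Phi(\eta)$ from $\cL\Phi(\eta\cup x)$ gives
\begin{align*}
D_x\cL\Phi(\eta)=D_x\Phi(\eta)&+\sum_{y\in\eta}D_xD_y\Phi(\eta\setminus y)-\int_{X\setminus B(x)}a(y)I_y(\eta)D_xD_y\Phi(\eta)\,dm(y)\\
&+\int_{B(x)}a(y)I_y(\eta)D_y\Phi(\eta)\,dm(y).
\end{align*}
We multiply by $\psi_\eta(x)=a(x)I_x(\eta)D_x\Phi(\eta)$ and integrate with respect to $m\otimes\mu_a$. The left hand side becomes $\norm{\cL\Phi}^2$. By Equation \eqref{EqGNZ}, the second and third terms on the right together contribute
\[
\bE_{\mu_a}\iint_{d(x,y)\geq R}a(x)a(y)I_xI_y\,\big(D_x\Phi(\eta\cup y)-D_x\Phi(\eta)\big)D_xD_y\Phi(\eta)\,dm(x)\,dm(y),
\]
which is non-negative since the bracket equals $D_xD_y\Phi(\eta)$. Hence
\[
\norm{\cL\Phi}^2\geq\cE(\Phi)+\bE_{\mu_a}\langle T\psi_\eta,\psi_\eta\rangle\geq(1-\lambda\norm T)\,\cE(\Phi)\geq\tfrac12\langle\cL\Phi,\Phi\rangle .
\]
By the spectral Theorem, $\cL$ has no spectrum in $(0,\frac12)$, which is the claim.
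\end{proof}

\subsection{Dependence on the activity}

\begin{lemma}\label{LemmaStability}
For any two activities $a$ and $a'$,
\[
\norm{v_a-v_{a'}}_{L^2(X)}\leq4\sqrt\lambda\,\norm T\,\norm{\sqrt a-\sqrt{a'}}_{L^2(X)} .
\]
\end{lemma}

\begin{proof}
Let $f$ be real and bounded with bounded support, and put $\Phi=\int_Xf(y)I_y\,dm(y)$. Then $\bE_{\mu_a}\Phi=\langle f,v_a\rangle$ and $|D_x\Phi|\leq T|f|(x)$. Define activities $a_t$ by $\sqrt{a_t}=(1-t)\sqrt a+t\sqrt{a'}$. The function $t\mapsto\bE_{\mu_{a_t}}\Phi$ is smooth on $[0,1]$, and for $0<t<1$ its derivative is the $\mu_{a_t}$-covariance of $\Phi$ and $\bS g_t$, where
\[
g_t=\partial_t\log a_t=2(\sqrt{a'}-\sqrt a)/\sqrt{a_t}
\]
on $\{a+a'>0\}$ and $g_t=0$ elsewhere. Lemma \ref{LemmaPoincare} yields
\[
\Var_{\mu_{a_t}}(\Phi)\leq2\lambda\norm T^2\norm f_2^2,\qquad \Var_{\mu_{a_t}}(\bS g_t)\leq8\norm{\sqrt a-\sqrt{a'}}_2^2 .
\]
The Lemma follows from the Cauchy--Schwarz inequality, integration over $t$ and duality.
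\end{proof}

\subsection{Proof of Theorem \ref{Theorem3}}

The variance bound is Lemma \ref{LemmaPoincare} applied to the real and imaginary parts of $\bS f$. For the second claim, fix $x$ and let $a_t$ equal $ta$ on $B(x)$ and $a$ elsewhere. Differentiating the series for $Z(a_t)$, we find
\[
-\log v_a(x)=\int_0^1\partial_t\log Z(a_t)\,dt=\int_0^1\int_{B(x)}a\,v_{a_t}\,dm\,dt .
\]
Since $\norm{\sqrt{a_t}-\sqrt a}_2^2\leq\lambda V$, Lemma \ref{LemmaStability} gives
\[
\int_{B(x)}a\,|v_{a_t}-v_a|\,dm\leq\lambda\sqrt V\cdot4\sqrt\lambda\,\norm T\sqrt{\lambda V}\leq4\theta\lambda V,
\]
and Equation \eqref{EqMeanField} follows. \qed

\section{Hard spheres in a horoball}\label{SecHoroball}

We first pass to limits of vacancy functions, and then show that one such limit in the horoball $\{b\geq0\}$ depends only on the height. In this Section $R\geq1$ and $\lambda$ are fixed, with $\theta\leq\frac12$.

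\subsection{Limits of vacancy functions}

The intensity of $\mu_a$ is at most $\lambda$, so Equation \eqref{EqAdmissible} gives
\begin{equation}\label{EqLipschitz}
|v_a(x)-v_a(y)|\leq C\lambda V d(x,y).
\end{equation}
The vacancy functions therefore form a relatively compact family for locally uniform convergence.

\begin{definition}
For a closed set $\Omega\subset X$, let $\sV(\Omega)$ be the set of locally uniform limits of sequences $v_{\lambda\chi_{\Lambda_i}}$, where the $\Lambda_i\subset\Omega$ are bounded Borel sets and every bounded subset of $\Omega$ lies in $\Lambda_i$ for all large $i$.
\end{definition}

Every $v\in\sV(\Omega)$ satisfies Equation \eqref{EqLipschitz}, and by Theorem \ref{Theorem3},
\begin{equation}\label{EqMeanFieldLimit}
\Big|\log v(x)+\lambda\int_{B(x)\cap\Omega}v\,dm\Big|\leq4\theta\lambda V .
\end{equation}

\begin{lemma}\label{LemmaGibbs}
For every $v\in\sV(X)$ there is a Gibbs measure with intensity measure $\lambda v\,dm$.
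\end{lemma}

\begin{proof}
Let $\Lambda_i$ be a sequence defining $v$. On a bounded Borel set $\Lambda$, the marginal of $\mu_{\lambda\chi_{\Lambda_i}}$ has density at most $\e^{\lambda m(\Lambda)}$ with respect to the Poisson process of intensity $\lambda$. By weak$^*$-compactness and a diagonal argument, a subsequence converges to a random packing, in the sense of expectations of bounded measurable functions that depend on a bounded region. The interaction has finite range, so the Gibbs property is expressed by such functions and passes to the limit. The same is true of the formula for the intensity.
\end{proof}

\subsection{Invariance along horospheres}

Averaging over $U$ would produce an invariant state, but could destroy the non-linear Equation \eqref{EqMeanFieldLimit}. We show that no averaging is needed. The argument is a version of the principle, familiar from \cite{SZ}, that a uniform spectral gap excludes dependence on boundary conditions in amenable geometries.

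\begin{proposition}\label{PropHoroball}
There is a $v\in\sV(\{b\geq0\})$ such that $v(x)=v(\gamma(b(x)))$ whenever $b(x)\geq0$.
\end{proposition}

\begin{proof}
By compactness and a diagonal argument, it suffices to prove the corresponding statement for each slab $\Omega=\{0\leq b\leq L\}$. For a relatively compact Borel set $E\subset U$ let
\[
\Lambda_E=\{g.\gamma(s):g\in E,\ 0\leq s\leq L\},\qquad v_E=v_{\lambda\chi_{\Lambda_E}} .
\]
Let $S$ be the compact set of $g\in U$ such that $d(g.\gamma(s),\gamma(s'))\leq R$ for some $s,s'\in[0,L]$, and put $\partial E=\{g\in E:gS\not\subset E\}$. We claim that
\begin{equation}\label{EqBoundary}
\int_{\Lambda_E}|v_{E'}-v_E|^2\,dm\leq5\,m(\Lambda_{\partial E})\qquad\text{whenever }E\subset E' .
\end{equation}
Indeed, condition the process in $\Lambda_{E'}$ on its points outside $\Lambda_E$. These points are at distance more than $R$ from $\Lambda_E\setminus\Lambda_{\partial E}$. The conditional law is therefore $\mu_a$ for a random activity $a$ that agrees with $\lambda\chi_{\Lambda_E}$ outside $\Lambda_{\partial E}$, and on $\Lambda_E\setminus\Lambda_{\partial E}$ the function $v_{E'}$ is the expectation of $v_a$. By Jensen's inequality and Lemma \ref{LemmaStability}, this set contributes at most $16\theta^2m(\Lambda_{\partial E})\leq4m(\Lambda_{\partial E})$ to the integral. The remaining set contributes at most $m(\Lambda_{\partial E})$.

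Since $U$ is amenable and unimodular, there are compact sets $E_i\subset U$ of positive measure such that, for every compact $E\subset U$, the proportion of $g\in E_i$ with $gE\subset E_i$ tends to $1$, see \cite{OW}. Let $g_i$ be uniformly distributed in $E_i$ and consider the random functions
\[
x\longmapsto v_{E_i}(g_i.x)=v_{g_i^{-1}E_i}(x).
\]
Along a subsequence they converge in law to a random function $v$. Its law is $U$-invariant, because the total variation distance between $g_i$ and $g_ig$ tends to zero for each $g\in U$. Moreover, for every compact $E$, the function $v$ almost surely belongs to the closure of $\{v_{E'}:E'\supset E\}$. So almost surely $v\in\sV(\Omega)$, and Equation \eqref{EqBoundary} holds with $v$ in place of $v_{E'}$ and $E=E_j$, for every $j$.

Let $v'$ be an independent copy of $v$. By invariance and Equation \eqref{EqHoroCoordinates},
\[
|E_j|\int_0^L\bE\,|v(\gamma(s))-v'(\gamma(s))|^2\,\e^{-2|\varrho|s}\,ds=\bE\int_{\Lambda_{E_j}}|v-v'|^2\,dm\leq20\,m(\Lambda_{\partial E_j}),
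\]
where $|E_j|$ is the Haar measure of $E_j$. The right hand side is $o(|E_j|)$, so $v=v'$ on $\Omega$ almost surely. Hence the restriction of $v$ to $\Omega$ is deterministic. Since its law is $U$-invariant, it is a $U$-invariant function.
\end{proof}

\section{Fronts for the delay equation}\label{SecFronts}

This Section is deterministic. We study the recursion that carries the profile of one interface between layers to the next. Subsection \ref{SubsecMonotone} shows that monotone interfaces become narrow, Subsection \ref{SubsecAncient} that interfaces with a long history are monotone, and Subsection \ref{SubsecPersistence} combines the two.

The methods are adapted from the theory of bistable fronts \cite{FM,Lui,FZ}, in particular the invasion of an unstable state \cite{Weinberger} and the sliding method \cite{BN,BH}. Square waves for delay equations with negative feedback are studied in \cite{MPN}. We give complete proofs, since we have to allow a general kernel and an arbitrary small error.

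\subsection{The limiting recursion}

Fix $c>\e$ and let $F(u)=c\,\e^{-u}$ and $f=F\circ F$, viewed as maps of $[0,c]$. The fixed point $u_*$ of $F$ satisfies $u_*\e^{u_*}=c$, so $-F'(u_*)=u_*>1$.

\begin{lemma}\label{LemmaCycle}
The map $F$ has a unique orbit of period two. It satisfies $u_-<u_*<u_+$ and $u_-u_+<1$. Moreover, $f^n(u)\to u_-$ for $u<u_*$ and $f^n(u)\to u_+$ for $u>u_*$.
\end{lemma}

\begin{proof}
Put $u_+-u_-=2s>0$. The equations $F(u_\pm)=u_\mp$ are equivalent to
\[
u_\pm=\frac{s\,\e^{\pm s}}{\sinh s},\qquad c=\frac{s}{\sinh s}\,\e^{s\coth s}.
\]
The last expression has logarithmic derivative $1/s-s/\sinh^2s>0$ and increases from $\e$ to $+\infty$. This gives existence and uniqueness, and $u_-u_+=(s/\sinh s)^2<1$. As $F$ is decreasing, $u_*$ lies between $u_-$ and $u_+$. The last claim holds since $f$ is increasing with exactly these three fixed points and $f'(u_*)>1$.
\end{proof}

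Let $\nu$ be an absolutely continuous probability measure with support $[0,+\infty)$. A \emph{profile} is a Borel function $\varphi:\R\to[0,c]$, and we define
\[
(\nu\star\varphi)(t)=\int\varphi(t+\tau)\,d\nu(\tau),\qquad P\varphi=F(\nu\star\varphi),\qquad Q=P^2 .
\]
The operator $P$ commutes with translations and reverses order, so $Q$ preserves order and maps non-decreasing profiles to non-decreasing profiles. The profiles $P\varphi$ are uniformly equicontinuous because $\nu$ has a density. Since $F$ is $c$-Lipschitz,
\begin{equation}\label{EqLocal}
(Q^n\varphi-Q^n\psi)_+\leq c^{2n}\,\nu^{*2n}\star(\varphi-\psi)_+ .
\end{equation}
The assumption on the support of $\nu$ gives a strong comparison principle for continuous profiles:
\begin{equation}\label{EqStrong}
\varphi\leq\psi\ \text{ and }\ Q\varphi(t)=Q\psi(t)\quad\Longrightarrow\quad\varphi=\psi\ \text{ on }[t,+\infty).
\end{equation}

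We fix $\alpha\in(u_-,u_*)$ and take $\beta\in(u_*,u_+)$ slightly smaller than $F(\alpha)$, so that $F(\alpha)>\beta$ and $F(\beta)<\alpha$. We then choose $\delta,D>0$ with
\begin{equation}\label{EqConstants}
F(\alpha+\delta)>\beta+\delta,\qquad F(\beta-\delta)<\alpha-\delta,\qquad c\,\nu([D,+\infty))<\delta .
\end{equation}
A profile is \emph{low} where it is at most $\alpha$ and \emph{high} where it is at least $\beta$. If $\varphi$ is low on $[t,t+D]$ then $P\varphi(t)>\beta+\delta$, and if it is high there then $P\varphi(t)<\alpha-\delta$.

\begin{definition}
A compact interval is an \emph{interface} of $\varphi$ if $\varphi$ is low on one component of its complement and high on the other. It is \emph{rising} if $\varphi$ is low on the left. If $\varphi$ is monotone and has an interface, its \emph{width} $w(\varphi)$ is the length of the interval $\{\alpha\leq\varphi\leq\beta\}$.
\end{definition}

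If $[p,q]$ is an interface of $\varphi$, then $[p-D,q]$ is an interface of $P\varphi$, and it contains $\{\alpha\leq P\varphi\leq\beta\}$. In particular, $w(P\varphi)\leq w(\varphi)+D$ for monotone $\varphi$.

\subsection{Monotone fronts}\label{SubsecMonotone}

We begin by showing that the state $u_*$ is invaded from both sides. Let $g_+$ equal $u_*$ on $(-\infty,0]$ and $\beta$ on $(0,+\infty)$, and let $g_-$ equal $\alpha$ on $(-\infty,0)$ and $u_*$ on $[0,+\infty)$.

\begin{lemma}\label{LemmaInvasion}
There are $n_1\geq1$ and $z\in\R$ such that $Q^{n_1}g_+(z-1)>\beta$ and $Q^{n_1}g_-(z)<\alpha$.
\end{lemma}

\begin{proof}
Fix $\kappa\in(1,u_*)$. Since $F'(u_*)=-u_*$, there is a $\sigma_o>0$ such that
\[
\pm\big(Q(u_*\pm\psi)-u_*\big)\geq\kappa^2\,\nu^{*2}\star\psi\qquad\text{whenever }0\leq\psi\leq\sigma_o .
\]
Choose $M$ with $\kappa\,\nu^{*2}([0,M])\geq1$, and let $\bar\tau>0$ be the mean of $\nu^{*2}$ conditioned on $[0,M]$. Choose $j$ with $f^j(u_*+\sigma_o/2)>\beta$ and $f^j(u_*-\sigma_o/2)<\alpha$. By Equation \eqref{EqLocal}, the following holds for all large $L$. If $\varphi\geq u_*+\sigma_o/2$ on $[-L/2,L/2]$ then $Q^j\varphi>\beta$ on $[-1,1]$, and if $\varphi\leq u_*-\sigma_o/2$ on $[-L/2,L/2]$ then $Q^j\varphi<\alpha$ on $[-1,1]$. We fix such an $L$ with $\kappa':=\kappa(1-M/L)>1$.

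Let $\psi(t)=(1-|t|/L)_+$. If $0\notin[t,t+M]$ then $\psi$ is convex on this interval and Jensen's inequality applies. Otherwise $\psi\geq1-M/L$ on it. In both cases
\[
\kappa^2(\nu^{*2}\star\psi)(t)\geq\kappa'\psi(t+\bar\tau).
\]
Therefore, if the two inequalities
\begin{equation}\label{EqBump}
\pm(Q^ng_\pm-u_*)\geq\sigma\,\psi(\cdot+n\bar\tau)
\end{equation}
hold for some $n$ and $\sigma\in(0,\sigma_o]$, then they hold for $n+1$ and $\min\{\kappa'\sigma,\sigma_o\}$.

For $n\geq1$, both left hand sides in Equation \eqref{EqBump} are continuous and non-negative. They are positive on $(-\infty,0)$, because $\nu$ has support $[0,+\infty)$. So Equation \eqref{EqBump} holds with some $\sigma>0$ as soon as $n\bar\tau>L$, and then with $\sigma=\sigma_o$ for some larger $n$. For this $n$ we take $n_1=n+j$ and $z=-n\bar\tau$.
\end{proof}

\begin{lemma}\label{LemmaNarrow}
There is a constant $W_o$ with the following property. If $\varphi$ is a non-decreasing profile with an interface and $w(\varphi)\leq W<+\infty$, then $w(P^n\varphi)\leq W_o$ for all $n\geq n(W)$. Here $n(W)$ does not depend on $\varphi$, and $n(0)=0$.
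\end{lemma}

\begin{proof}
By Lemma \ref{LemmaInvasion} and Equation \eqref{EqLocal}, there are $L>0$ and $0<\sigma<\min\{u_*-\alpha,\beta-u_*\}$ such that, for all profiles $\psi$,
\begin{align*}
\psi\geq g_+-\sigma\ \text{ on }[-L,L]\quad&\Longrightarrow\quad Q^{n_1}\psi(z-1)>\beta,\\
\psi\leq g_-+\sigma\ \text{ on }[-L,L]\quad&\Longrightarrow\quad Q^{n_1}\psi(z)<\alpha .
\end{align*}
Take $p\leq q$ with $q-p=w(\varphi)$ such that $\varphi<\alpha$ on $(-\infty,p)$ and $\varphi>\beta$ on $(q,+\infty)$. Let $I\subset[p,q]$ be the interval on which $|\varphi-u_*|\leq\sigma$.

Suppose first that $I$ has length greater than $L$. Then the two implications apply to $\varphi(q+\cdot)$ and $\varphi(p+\cdot)$ respectively. So $Q^{n_1}\varphi(q+z-1)>\beta$ and $Q^{n_1}\varphi(p+z)<\alpha$, and by monotonicity
\[
w(Q^{n_1}\varphi)\leq w(\varphi)-1 .
\]
Otherwise $\varphi\leq u_*-\sigma$ to the left and $\varphi\geq u_*+\sigma$ to the right of an interval of length $L$. Choose $n_2\geq1$ with $f^{n_2}(u_*-\sigma)<\alpha$ and $f^{n_2}(u_*+\sigma)>\beta$. Equation \eqref{EqLocal} then gives
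\[
w(Q^{n_2}\varphi)\leq W_1
\]
with a constant $W_1$ independent of $\varphi$.

We now iterate this alternative. The first case can occur at most $W$ times before the second one does, so the width is at most $W_1$ after at most $n_1W+n_2$ applications of $Q$. Once it is in $[0,W_1]$, it returns to this range within every $n_1+n_2$ further applications. Each application of $P$ adds at most $D$ to the width, so $W_o=W_1+2D(n_1+n_2)$ works.
\end{proof}

\subsection{Fronts with an infinite past}\label{SubsecAncient}

\begin{lemma}\label{LemmaAncient}
Let $W<+\infty$ and let $(\varphi_n)_{n\leq0}$ be profiles with $\varphi_{n+1}=Q\varphi_n$ for $n<0$, each having a rising interface $[x_n,x_n+W]$. Then every $\varphi_n$ is non-decreasing.
\end{lemma}

\begin{proof}
Let $\sA$ be the set of all $\varphi_0$ that occur in such a sequence with $x_0=0$. Every $\varphi_n(x_n+\cdot)$ belongs to $\sA$. Any two interfaces of $\varphi_{n+1}$ meet, so $|x_{n+1}-x_n|\leq W+2D$. Together with equicontinuity, this shows that $\sA$ is compact for locally uniform convergence.

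From $f^n(0)\leq\varphi_0\leq f^n(c)$ we get $u_-\leq\varphi\leq u_+$ for all $\varphi\in\sA$. Comparing $\varphi_{-n}$ with the constants $\alpha$ and $\beta$ in Equation \eqref{EqLocal}, and taking $n$ large, we also get
\begin{equation}\label{EqLimits}
\varphi(t)\to u_\pm\ \text{ as }t\to\pm\infty,\quad\text{uniformly for }\varphi\in\sA .
\end{equation}

\emph{Step 1: $\varphi<u_+$ everywhere for every $\varphi\in\sA$.} If $\varphi_0(t)=u_+$, then Equation \eqref{EqStrong} gives $\varphi_n=u_+$ on $[t,+\infty)$ for all $n<0$. Let $t_o$ be the least $t$ with the latter property, which is finite by Equation \eqref{EqLimits}. Take $\varepsilon>0$ with $c^2\nu([0,\varepsilon])<1$, and let $M$ be the supremum of $u_+-\varphi_n(t)$ over $n<0$ and $t\geq t_o-\varepsilon$. On this half line we have $|P\varphi_n-u_-|\leq c\,\nu([0,\varepsilon])M$, and hence $u_+-Q\varphi_n\leq c^2\nu([0,\varepsilon])M$. It follows that $M=0$, contradicting the choice of $t_o$.

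\emph{Step 2: reduction to a compact interval.} For $\zeta>0$ put
\[
M(\zeta)=\sup_{\varphi\in\sA}\,\sup_{t\in\R}\,(\varphi(t)-\varphi(t+\zeta))_+ .
\]
Let $\varphi=\varphi_0\in\sA$, write $\psi=\varphi_{-1}$ and set $\psi'=\min\{\psi,\psi(\cdot+\zeta)\}$. Then $0\leq\psi-\psi'\leq M(\zeta)$. Applying the inequality $1-\e^{-x}\leq x$ twice gives first $0\leq P\psi'-P\psi\leq M(\zeta)P\psi'$ and then
\[
\varphi(t)-\varphi(t+\zeta)\leq Q\psi(t)-Q\psi'(t)\leq M(\zeta)\,\varphi(t)\,(\nu\star P\psi')(t).
\]
As $t\to-\infty$ we have $\varphi(t)\to u_-$, while $P\psi'\leq u_+$ everywhere. As $t\to+\infty$ we have $(\nu\star P\psi')(t)\to u_-$, while $\varphi\leq u_+$. Both limits are uniform in $\varphi$ and $\zeta$. Since $u_-u_+<1$, there are $L$ and $\vartheta<1$, independent of $\varphi$ and $\zeta$, such that $\varphi(t)-\varphi(t+\zeta)\leq\vartheta M(\zeta)$ for $|t|\geq L$. Consequently
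\begin{equation}\label{EqCore}
\varphi(t)\leq\varphi(t+\zeta)\ \text{ for all }\varphi\in\sA,\ |t|\leq L\quad\Longrightarrow\quad M(\zeta)=0 .
\end{equation}

\emph{Step 3: sliding.} The set $\{\zeta>0:M(\zeta)=0\}$ is closed in $(0,+\infty)$. By Step 1 and compactness, $\varphi(t)$ is bounded away from $u_+$ for $\varphi\in\sA$ and $|t|\leq L$. So the set contains all large $\zeta$, by Equations \eqref{EqLimits} and \eqref{EqCore}.

To see that it is open, suppose that $M(\zeta)=0$ and that $\varphi(t)=\varphi(t+\zeta)$ for some $t$ and some $\varphi=Q\psi\in\sA$ as above. By Equation \eqref{EqStrong}, $\psi$ is $\zeta$-periodic on $[t,+\infty)$, and therefore equal to its limit $u_+$ there. Then $\varphi(t)=u_+$, which contradicts Step 1. Thus the inequalities in Equation \eqref{EqCore} are strict, and by compactness they persist for nearby $\zeta$. We conclude that $M(\zeta)=0$ for all $\zeta>0$.
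\end{proof}

\subsection{Persistence of layers}\label{SubsecPersistence}

\begin{proposition}\label{PropPersistence}
Let $\nu_R$ be probability measures on $[0,+\infty)$ converging weakly to $\nu$ as $R\to+\infty$. Let $u_R$ be profiles that vanish on $(-\infty,0)$ and are Lipschitz on $[0,+\infty)$ with a common constant, and suppose that
\begin{equation}\label{EqDelay}
\big|u_R(s)-F\big((\nu_R\star u_R)(s-R)\big)\big|\leq\varepsilon_R,\qquad s\geq0,
\end{equation}
where $\varepsilon_R\to0$. Put $W=W_o+1$. For all large $R$ there are intervals $[p_n,q_n]$, $n\geq0$, with
\[
q_n-p_n\leq W,\qquad|p_{n+1}-p_n-R|\leq W+D,
\]
such that $u_R$ is high on $(q_n,p_{n+1})$ for even $n$ and low there for odd $n$.
\end{proposition}

\begin{proof}
We say that a point has \emph{type} $n$ if $u_R$ is high there and $n$ is even, or if $u_R$ is low there and $n$ is odd. For large $R$ we have $\varepsilon_R<\delta$ and $c\,\nu_R([D,+\infty))<\delta$. Equations \eqref{EqConstants} and \eqref{EqDelay} then give, for $s\geq0$,
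\begin{equation}\label{EqRule}
[s-R,s-R+D]\text{ has type }n\quad\Longrightarrow\quad s\text{ has type }n+1 .
\end{equation}

Set $p_0=q_0=0$. The half line $(-\infty,0)$ has type $-1$, so $(0,R-D)$ has type $0$. Suppose inductively that $q_n-p_n\leq W$ and that $(q_n,p_n+R-D)$ has type $n$. By Equation \eqref{EqRule}, the interval $(q_n+R,p_n+2R-2D)$ has type $n+1$. Extend these two intervals to maximal intervals of their types. Let $p_{n+1}$ be the right endpoint of the first and $q_{n+1}$ the left endpoint of the second. Then
\[
p_n+R-D\leq p_{n+1}\leq q_{n+1}\leq q_n+R,
\]
and by continuity $\{u_R(p_{n+1}),u_R(q_{n+1})\}=\{\alpha,\beta\}$. A second use of Equation \eqref{EqRule} shows that $(q_{n+1},p_{n+1}+R-D)$ has type $n+1$. We have $q_{n+1}-p_{n+1}\leq W+D$, and the induction continues as long as this length is at most $W$.

Assume that, along a sequence $R\to+\infty$, there is a first index $n_R\geq1$ at which the length exceeds $W$. Consider the profiles
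\[
t\longmapsto u_R(p_{n_R}+jR+t),\qquad-n_R\leq j\leq0 .
\]
For fixed $j$, the interval with index $n_R+j$ stays bounded in the coordinate $t$, while the neighbouring intervals go to infinity. After passing to a subsequence, $n_R$ is constant or tends to infinity, the endpoints of these intervals converge, and the profiles converge to limits $\varphi_j$. The convergence is locally uniform, except at the single jump when $j=-n_R$. As $\nu$ has no atoms, Equation \eqref{EqDelay} gives $\varphi_{j+1}=P\varphi_j$. Each $\varphi_j$ has an interface of length at most $W+D$, and $\varphi_0$ takes the values $\alpha$ and $\beta$ at two points at distance at least $W$.

If $n_R=n$ is constant, then $\varphi_{-n}$ is a translate of $c\chi_{[0,+\infty)}$ away from the jump, because $(\nu_R\star u_R)(s-R)\leq c\,\nu_R([R-s,+\infty))\to0$ for fixed $s$. This step function has width $0$, so $\varphi_0$ is monotone and $w(\varphi_0)\leq W_o$ by Lemma \ref{LemmaNarrow}.

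If $n_R\to+\infty$, then every second $\varphi_j$ has a rising interface, and Lemma \ref{LemmaAncient} shows that all $\varphi_j$ are monotone. Their widths are at most $W+2D$. Applying Lemma \ref{LemmaNarrow} to a non-decreasing $\varphi_j$ with $-j$ large, we again get $w(\varphi_0)\leq W_o$.

In both cases $\varphi_0$ is monotone, so it lies between $\alpha$ and $\beta$ on an interval of length at least $W>W_o$. This is a contradiction.
\end{proof}

\section{The phase transition}\label{SecProofs}

We now apply Proposition \ref{PropPersistence} to the state constructed in Section \ref{SecHoroball}, and then move the boundary of the horoball to infinity.

\subsection{Proof of Theorem \ref{Theorem2}}

Take $q=3$ in Theorem \ref{Theorem3}. Since $\lambda V\to c$, we have $\theta=O(V^{-1/3})$, so Section \ref{SecHoroball} applies for all large $r$. Let $v$ be given by Proposition \ref{PropHoroball}, and set $u_R(s)=c\,v(\gamma(s))$ for $s\geq0$ and $u_R(s)=0$ for $s<0$. By the definition of $\nu_R$,
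\[
\lambda\int_{B(\gamma(s))\cap\{b\geq0\}}v\,dm=\frac{\lambda V}{c}\,(\nu_R\star u_R)(s-R).
\]
Equation \eqref{EqMeanFieldLimit} therefore implies Equation \eqref{EqDelay} with $\varepsilon_R=O(\theta+|\lambda V-c|)$. The other assumptions of Proposition \ref{PropPersistence} hold by Equation \eqref{EqLipschitz} and Lemma \ref{LemmaHeights}, and we obtain intervals $[p_n,q_n]$ for $n\geq0$.

Keep $r$ fixed and large. The function $x\mapsto v(\exp(p_{2j}H_o).x)$ belongs to $\sV(\{b\geq-p_{2j}\})$. Along a subsequence $j\to+\infty$ it converges to an element of $\sV(X)$, which has the form $c^{-1}\tilde u_R(b(x))$ for a Lipschitz profile $\tilde u_R$. We may assume that the intervals $[p_{2j+n},q_{2j+n}]-p_{2j}$ converge for every $n\in\Z$, and from now on $[p_n,q_n]$ denotes the limit. Then $\tilde u_R$ satisfies Equation \eqref{EqDelay} for all $s\in\R$, and the conclusion of Proposition \ref{PropPersistence} for all $n\in\Z$. Lemma \ref{LemmaGibbs} provides a Gibbs measure of the required form with $u_r=(\lambda V/c)\tilde u_R$, and (1) holds.

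For (2), consider a sequence $R\to+\infty$ and points $s_R\in(q_n,p_{n+1})$, with $n=n_R$ even, whose distance to both endpoints tends to infinity. For each fixed $j\leq0$, the same is true of $s_R+jR$ in $(q_{n+j},p_{n+j+1})$. Subsequential limits $\varphi_j$ of the profiles $\tilde u_R(s_R+jR+\cdot)$ therefore satisfy $\varphi_{j+1}=P\varphi_j$, and $\varphi_j\geq\beta$ everywhere for even $j$. Hence $f^i(\beta)\leq\varphi_0\leq f^i(c)$ for all $i$, and $\varphi_0=u_+$ by Lemma \ref{LemmaCycle}. Thus $u_r(s_R)\to u_+$. For odd $n$ the same argument gives $u_r(s_R)\to u_-$. Since the sequence was arbitrary, (2) follows. \qed

\subsection{Proof of Theorem \ref{Theorem1}}

If the first claim failed, there would be radii $r\to+\infty$ and fugacities with $\lambda V\to c\in[c_1,c_2]$ for which all Gibbs measures are $G$-invariant. For large $r$, however, the Gibbs measure in Theorem \ref{Theorem2} has a continuous non-constant density, so it is not $G$-invariant. Its translates under $G$ are Gibbs measures as well, so uniqueness fails. Since $c_1>\e$ is arbitrary, we get $\limsup_{r\to+\infty}\lambda_c(r)V\leq\e$, and Equation \eqref{EqMP} gives the matching lower bound. \qed

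\appendix

\section{Uniqueness below the threshold}

For completeness we recall the argument of Michelen and Perkins \cite{MP1,MP2} for Equation \eqref{EqMP}. Suppose that $\lambda V<\e$. Given an activity $a$ and a point $x$, let $a^s=a\chi_{\{d(x,\cdot)>s\}}$ and $a_y=a^{d(x,y)}$. Sorting packings by their point nearest to $x$ gives
\[
Z(a^s)=1+\int_{d(x,y)>s}a(y)\,v_{a_y}(y)\,Z(a_y)\,dm(y).
\]
This function of $s$ is absolutely continuous, and integrating its logarithmic derivative over $[0,R]$ yields
\[
\sqrt{v_a(x)}=\exp\Big(-\frac12\int_{B(x)}a\,z^2\,dm\Big),\qquad z(y)=\sqrt{v_{a_y}(y)} .
\]
Write $I=\int_{B(x)}az^2\,dm$. By the Cauchy--Schwarz inequality, the derivative of the right hand side with respect to $z\in L^\infty$ has norm at most $\e^{-I/2}\sqrt{I\lambda V}\leq\sqrt{\lambda V/\e}$. It follows by induction that
\[
\big|\sqrt{v_a(x)}-\sqrt{v_{a'}(x)}\big|\leq(\lambda V/\e)^{n/2}
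\]
whenever $a=a'$ on the ball of radius $nR$ around $x$.

The correlation function of $\mu_a$ at a packing $\{x_1,\dots,x_k\}$ is $\prod_ia(x_i)v_{a_i}(x_i)$, where $a_i$ is obtained by setting $a$ to zero on $\bigcup_{j<i}B(x_j)$. In a large ball, the correlation functions are thus asymptotically independent of the boundary condition. So all Gibbs measures have the same correlation functions. These determine the measure, since the number of points in a bounded set is bounded.

\end{document}
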